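\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathscr{F}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Complex zero decreasing operators]{The P\'olya--Schur program and non-real zeros.\\ Complex zero decreasing operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We characterize the linear operators of infinite rank on real polynomials that never increase the number of non-real zeros. This extends the theorems of P\'olya--Schur and Borcea--Br\"and\'en from preserving real zeros to counting them, and for diagonal operators it answers a problem of Laguerre and Karlin. We also show that Laguerre's theorem on such operators has no converse, and we prove the tropical rule of signs conjectured by Forsg{\aa}rd, Novikov and Shapiro.
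\end{abstract}

\section{Introduction}

Many classical operations on real polynomials do more than keep real zeros real: they never increase the number of non-real zeros. Rolle's theorem says this for differentiation, and theorems of Hermite--Poulain and of Laguerre give large families of further examples, see \cite{CC2}. The operators that merely preserve real-rootedness were determined by P\'olya and Schur \cite{PS} in the diagonal case and by Borcea and Br\"and\'en \cite{BB} in general, and Br\"and\'en \cite{Br} carried the theory over to Bargmann--Fock spaces. The finer problem, in which the non-real zeros are counted, has remained open. For diagonal operators it is known as the Karlin--Laguerre problem \cite{Ka,BCC}, and for general operators it is posed in \cite{CC2}. The answers known to us concern sequences that are interpolated by polynomials \cite{CC1} or obey a growth restriction \cite{BCCG,BCC}. The positive sequences found there are all of Laguerre's kind.

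Here we solve the problem for every operator of infinite rank (Theorem~\ref{main}). The answer is a family of determinants formed from the images of the powers $(x-y)^n$, and the smallest of these determinants govern the preservation of real-rootedness. We then show that the answer cannot be put in Laguerre's form: Theorem~\ref{factorial} gives counterexamples with factorial decay, and Corollary~\ref{hutch} shows that every sufficiently log-concave sequence has the property. The latter follows from a conjecture of Forsg{\aa}rd, Novikov and Shapiro \cite{FNS}, which we prove as Theorem~\ref{trop}. Operators of finite rank are not treated.

\section{Complex zero decreasing operators}

Let $H=\{z\in\CC:\Im z>0\}$, and let $\RR_n[x]$ be the space of real polynomials of degree at most $n$, with $\RR_{-1}[x]=\{0\}$. For a real polynomial $f$, write $Z_c(f)$ and $Z_+(f)$ for the numbers of non-real and of positive zeros, counted with multiplicity. We set $Z_c(0)=0$ and call $f$ \emph{real-rooted} if $Z_c(f)=0$. A linear operator $T:\RR[x]\to\RR[x]$ is \emph{complex zero decreasing} if
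$$
Z_c(Tf)\le Z_c(f)\qquad\text{for all } f\in\RR[x].
$$
A real sequence $(\gamma_k)_{k\ge0}$ is complex zero decreasing if the operator $x^k\mapsto\gamma_kx^k$ is.

It was shown in \cite{BB} that the preservation of real-rootedness by an operator of rank at least three can be read off from the polynomials
$$
G_n(z,y)=T\big((x-y)^n\big)(z).
$$
The same polynomials solve the counting problem. For $z_1,\dots,z_k\in H$ put $(\zeta_1,\dots,\zeta_{2k})=(z_1,\overline{z_1},\dots,z_k,\overline{z_k})$ and
$$
W_{n,k}(z_1,\dots,z_k;y)=\det\big(G_{n+j-1}(\zeta_i,y)\big)_{i,j=1}^{2k}.
$$
Up to a nonzero constant, this is the Wronskian with respect to $y$ of the $2k$ polynomials $G_{n+2k-1}(\zeta_i,y)$.

\begin{theorem}\label{main}
Let $T:\RR[x]\to\RR[x]$ be a linear operator of infinite rank, and let $e$ be the least integer with $T(x^e)\ne0$. The following are equivalent.
\begin{enumerate}
\item $T$ is complex zero decreasing.
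\item For all $y\in\RR$, $n\ge e$ and nonzero $q\in\RR[x]$, the polynomial $T\big((x-y)^nq\big)$ is nonzero and has at most $\deg q$ non-real zeros.
\item $W_{n,k}(z_1,\dots,z_k;y)\ne0$ for all $y\in\RR$, $n\ge e$, $k\ge1$ and distinct $z_1,\dots,z_k\in H$.
\end{enumerate}
\end{theorem}

For sequences the criterion involves only the \emph{Jensen polynomials}
$$
g_n(z)=\sum_{k=0}^n\binom nk\gamma_kz^k .
$$
The case $d=0$ below is the real-rootedness of the $g_n$, as in the P\'olya--Schur theorem.

\begin{corollary}\label{seq}
A sequence of nonzero real numbers is complex zero decreasing if and only if, for all $n,d\ge0$, every real linear combination of $g_n,g_{n+1},\dots,g_{n+d}$ has at most $d$ non-real zeros.
\end{corollary}

\begin{proof}
The operator is injective, so $e=0$. For $y\neq0$ we have $G_n(z,y)=(-y)^ng_n(-z/y)$, so Theorem~\ref{main}~(2) is the stated condition. For $y=0$ it holds automatically.
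\end{proof}

We need two lemmas. The first is P\'olya's criterion for a Chebyshev system \cite{Po}. See \cite{Kp} for a recent use of it in total positivity.

\begin{lemma}\label{polya}
Let $U_1\subset\dots\subset U_r$ be vector spaces of real analytic functions on an open interval $I$, with $\dim U_j=j$. Suppose that, for each $j$, no nonzero member of $U_j$ has a zero of multiplicity at least $j$. Then every nonzero member of $U_r$ has at most $r-1$ zeros in $I$, counted with multiplicity.
\end{lemma}

\begin{proof}
A function $u_1$ spanning $U_1$ has no zeros, which settles $r=1$. The space $U_j'=\{(u/u_1)':u\in U_{j+1}\}$ has dimension $j$. If a nonzero $(u/u_1)'\in U_j'$ had a zero of multiplicity at least $j$, then for a suitable constant $c$ the nonzero function $u-cu_1\in U_{j+1}$ would have a zero of multiplicity at least $j+1$. So the spaces $U_1'\subset\dots\subset U_{r-1}'$ satisfy the hypothesis, and the lemma follows by induction and Rolle's theorem.
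\end{proof}

\begin{lemma}\label{kernel}
Suppose that $T$ has infinite rank and preserves real-rootedness, and let $e$ be the least integer with $T(x^e)\neq0$. Then $\deg T(x^n)$ is strictly increasing for $n\ge e$. In particular $\ker T=\RR_{e-1}[x]$.
\end{lemma}

\begin{proof}
We use the following fact.
\begin{equation}\label{pencil}
\text{If $B\ne0$ and $A+sB$ is real-rooted for all $s\in\RR$, then $\deg A\le\deg B+1$.}
\end{equation}
Indeed, otherwise $\Im(A/B)$ changes sign on a large semicircle in $H$, so $A/B$ takes a real value in $H$.

Let $M_n$ be the largest degree in $T(\RR_n[x])$. This sequence is nondecreasing and unbounded, and we must show that $M_{n-1}<M_n$ for all $n>e$. Call $n>e$ \emph{bad} if $M_{n-1}=M_n<M_{n+1}$. Whenever $n>e$ and $M_{n-1}=M_n$, there is a bad index that is at least $n$. So it suffices to show that no index is bad.

Let $n$ be bad. For $f\in\RR_n[x]$ let $\ell(f)$ be the coefficient of $z^{M_n}$ in $Tf$. The function $\ell\big(\prod_{i=1}^n(x-x_i)\big)$ is symmetric and affine in each $x_i$. It is not constant, because $\ell$ does not vanish identically on $\RR_{n-1}[x]$. Hence it takes both signs on the connected set $\{x_1<\dots<x_n\}$, and $\ell(f_0)=0$ for some $f_0$ with $n$ simple real zeros.

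Every $f\in\ker\ell$ close to $f_0$ is real-rooted of degree $n$. For such $f$ the polynomial $T(xf)+s\,Tf$ is real-rooted for all real $s$, while
$$
\deg T(xf)=M_{n+1}\ge\deg Tf+2 .
$$
So $Tf=0$ by \eqref{pencil}. Thus $T$ vanishes on $\ker\ell$, and $T$ has rank one on $\RR_n[x]$. Since $T$ has rank at least two on $\RR_{n+1}[x]$, no index larger than $n$ is bad. Therefore $M_{n+2}>M_{n+1}$.

Choose $v\in\RR_n[x]$ with $B=Tv\ne0$, and fix $s\in\RR$. For small $\epsilon\neq0$ with $s/\epsilon\le0$, the polynomial $(x^2+s/\epsilon)(f_0+\epsilon v)$ is real-rooted. As $Tf_0=0$, its image tends to $T(x^2f_0)+sB$ when $\epsilon\to0$. By Hurwitz's theorem this limit is real-rooted. But $\deg T(x^2f_0)=M_{n+2}\ge\deg B+2$, which contradicts \eqref{pencil}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1). Then $Z_c\big(T((x-y)^nq)\big)\le Z_c(q)\le\deg q$, and the image is nonzero by Lemma~\ref{kernel}. This is (2).

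The determinant $W_{n,k}$ vanishes exactly when the real linear map
\begin{equation}\label{map}
\RR_{2k-1}[x]\to\CC^k,\qquad q\mapsto\Big(T\big((x-y)^nq\big)(z_i)\Big)_{i=1}^k
\end{equation}
has a nontrivial kernel. For a nonzero $q$ in this kernel, $T((x-y)^nq)$ is either zero or has at least $2k>\deg q$ non-real zeros. So (2) implies (3).

Assume (3). Since $T$ annihilates $\RR_{e-1}[x]$, we may write $T=S\circ(d/dx)^e$. Then
$$
T\big((x-y)^{n+e}\big)=\frac{(n+e)!}{n!}\,S\big((x-y)^n\big),
$$
so $S$ satisfies (3) with $e=0$. Differentiation is complex zero decreasing, so we may assume that $e=0$. We first prove:
\begin{equation}\label{distinct}
\text{If $f\ne0$ and $Tf$ vanishes at $k$ distinct points of $H$, then $Z_c(f)\ge2k$.}
\end{equation}
Call the points $z_1,\dots,z_k$, and for $m\ge2k-1$ let
$$
V_m=\{u\in\RR_m[x]:Tu(z_1)=\dots=Tu(z_k)=0\}.
$$
This space has real codimension at most $2k$ in $\RR_m[x]$. Since \eqref{map} is injective, for each real $y$ the space $V_m$ meets the $2k$-dimensional space $(x-y)^{m-2k+1}\RR_{2k-1}[x]$ only in $0$. Hence $\dim V_m=m-2k+1$, and no nonzero member of $V_m$ has a real zero of multiplicity at least $\dim V_m$. In particular $V_{2k-1}=\{0\}$, so $N=\deg f\ge2k$. Lemma~\ref{polya}, applied on $\RR$ to $V_{2k}\subset\dots\subset V_N$, shows that $f$ has at most $N-2k$ real zeros. This proves \eqref{distinct}.

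Now let $f\ne0$ be arbitrary, and suppose that $Tf$ has at least $k$ zeros in $H$, counted with multiplicity. Write $f=hp$, where $h$ is real-rooted and $\deg p=Z_c(f)$. By \eqref{distinct} with one point, $Th$ has no zeros in $H$. Near a zero of $Tf$ in $H$ of multiplicity $\mu$, the equation $Tf/Th=-\epsilon$ therefore has $\mu$ distinct solutions for all small $\epsilon>0$. So $T\big(h(p+\epsilon)\big)$ vanishes at $k$ distinct points of $H$, and \eqref{distinct} gives
$$
2k\le Z_c\big(h(p+\epsilon)\big)\le\deg p=Z_c(f).
$$
This is (1).
\end{proof}

\begin{remark}
The proof shows that an operator of infinite rank preserves real-rootedness if and only if the determinants $W_{n,1}$, $n\ge e$, do not vanish. This recovers a form of the theorem of \cite{BB} from Rolle's theorem, without Grace's theorem.

The proof also shows that the factor $S$ is complex zero decreasing whenever $T$ is. Apply this to $f\mapsto(Tf)'$ with $T$ diagonal. It follows that if a sequence $(\gamma_k)$ of nonzero numbers is complex zero decreasing, then so is $(\gamma_{k+1})$.
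\end{remark}

\begin{example}
Suppose that for each real $y$ the polynomials $G_n(\cdot,y)$ have degree $n$ and are orthogonal with respect to a positive measure on $\RR$ of infinite support. A nonzero combination of $G_n,\dots,G_{n+d}$ is orthogonal to $\RR_{n-1}[z]$, so it changes sign at least $n$ times. Hence (2) holds. This covers $T=\exp(-\frac12d^2/dx^2)$, for which the $G_n$ are shifted Hermite polynomials.

The sequence $\gamma_k=1+k+k^2$ preserves real-rootedness but is not complex zero decreasing. The counterexample of Craven and Csordas \cite{CC2} is $(x+1)^6(x^2+x/2+1/5)$, whose image has four non-real zeros. Theorem~\ref{main} explains why a counterexample of this shape had to exist.
\end{example}

\begin{remark}
The inequality extends to entire functions. Let $\FF_\alpha$ be the Bargmann--Fock space with norm $\|\sum a_nx^n\|^2=\sum n!\,\alpha^{-n}|a_n|^2$. By \cite[Theorem 3.2]{Br}, a complex zero decreasing operator $T$ of infinite rank extends to a bounded operator $\FF_\alpha\to\FF_\beta$ for some $\alpha,\beta>0$. Let $p$ be a real polynomial, and let $\varphi\in\FF_{\alpha'}$, with $\alpha'<\alpha$, be a real function in the Laguerre--P\'olya class. As in the proof of \cite[Theorem 3.1]{Br}, there are real-rooted polynomials $\varphi_n$ converging to $\varphi$ in $\FF_{\alpha'}$. Then $p\varphi_n\to p\varphi$ in $\FF_\alpha$, so $T(p\varphi_n)\to T(p\varphi)$ uniformly on compact sets. By Hurwitz's theorem, $T(p\varphi)$ is zero or has at most $Z_c(p)$ non-real zeros.
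\end{remark}

\section{Laguerre's theorem has no converse}

Call $(\gamma_k)$ a \emph{Laguerre sequence} if $\gamma_k=\varphi(k)$ for all $k\geq0$, where
$$
\varphi(z)=Ce^{cz-bz^2}\prod_j(1+z/x_j)e^{-z/x_j},
$$
with $C>0$, $c\in\RR$, $b\ge0$, $x_j>0$ and $\sum_jx_j^{-2}<\infty$. Laguerre proved that such sequences are complex zero decreasing, see \cite{CC2}. Conversely, a positive complex zero decreasing sequence with $\limsup\gamma_k^{1/k}>0$ is a Laguerre sequence \cite{BCCG}, and the growth restriction was relaxed in \cite{BCC}. One could hope that no restriction is needed, so that Corollary~\ref{seq} would have a transcendental companion as in the P\'olya--Schur theorem. This fails already when $\log(1/\gamma_k)=O(k\log k)$.

\begin{theorem}\label{factorial}
Let $a$ be a sufficiently large real number. Every sequence with
$$
\tfrac23\le\gamma_0\le2,\qquad\gamma_k=\frac1{\Gamma(ak+1)}\quad(k\ge1)
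$$
is complex zero decreasing. It is a Laguerre sequence only if $\gamma_0=1$.
\end{theorem}

\begin{lemma}\label{rigid}
For a Laguerre sequence, the numbers $\gamma_{k+1}^2/(\gamma_k\gamma_{k+2})$ are bounded, and $\gamma_0$ is determined by $\gamma_1,\gamma_2,\dots$.
\end{lemma}

\begin{proof}
Let $\delta_k=\log\big(\gamma_{k+1}^2/(\gamma_k\gamma_{k+2})\big)$. By Frullani's integral,
$$
\delta_k=2b+\sum_j\int_0^\infty e^{-(k+x_j)t}\,\frac{(1-e^{-t})^2}{t}\,dt=\int_{(0,1]}s^k\,d\nu(s)
$$
for a finite positive measure $\nu$ on $(0,1]$. Hence $0\le\delta_k\le\delta_0$. The numbers $\delta_1,\delta_2,\dots$ determine $s\,d\nu(s)$, hence $\nu$ and $\delta_0$, and hence $\gamma_0$.
\end{proof}

The main step is a version of Krein's logarithmic integral test for indeterminate moment problems, made uniform in the zeros of the polynomial. Let $X$ be a standard Cauchy random variable, and let $\sigma$ be independent of $X$ and uniform on $[\frac12,1]$. Put
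$$
Y=|X|^{2/a},\qquad W=\sigma Y .
$$
For $a>2$ we have $\EE Y=\EE Y^{-1}=1/\cos(\pi/a)$. Thus for $a\ge5$,
\begin{equation}\label{moments}
\EE W=\frac{3}{4\cos(\pi/a)}<1,\qquad\EE W^{-1}=\frac{2\log2}{\cos(\pi/a)}<2 .
\end{equation}
Write a complex number $\zeta$ as $\omega^2$ with $\Im\omega\ge0$. The symmetry of $X$ and Poisson's formula give $\EE\log|1-\zeta X^2|=2\log|1-i\omega|$. Therefore
\begin{equation}\label{poisson}
\EE\log|1-\zeta X^2|\ge0\quad(\zeta\in\CC),\qquad\EE\log|1-\zeta X^2|=\log(1+\zeta)\quad(\zeta>0).
\end{equation}

\begin{lemma}\label{jensen}
If $a$ is sufficiently large, then for all $x>0$,
$$
\log|1-x|\le\EE\log|1-xW|+\EE\log\big(1+(x\sigma)^a\big).
$$
\end{lemma}

\begin{proof}
The function $\ell(v)=\EE\log|1-v\sigma|$ is continuous and bounded below on $[0,\infty)$. The quotient $\kappa(v)=\ell(v)/v$ tends to $-\frac34$ at $0$ and to $0$ at infinity, so it is bounded and uniformly continuous. The difference $\kappa(x)-x^{-1}\log|1-x|$ is positive on $(0,1)$. It tends to $\frac14$ as $x\to0$ and to $+\infty$ as $x\to1$. Hence it is bounded below by a positive constant on $(0,x_1]$ for some $x_1>1$.

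As $a\to\infty$ we have $\EE|Y-1|\to0$. Therefore
$$
x^{-1}\,\EE\log|1-xW|=\EE\big(Y\kappa(xY)\big)\longrightarrow\kappa(x)
$$
uniformly on $(0,x_1]$. This proves the inequality for $x\le x_1$ and all large $a$.

There is a constant $c>0$ such that $\EE\log^+(x\sigma)\ge c\log x$ for $x\ge x_1$. For such $x$ the right-hand side of the inequality is at least $\inf\ell+ac\log x$. When $a$ is large this exceeds $\log x\ge\log|1-x|$ for all $x\ge x_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factorial}]
The function $1/\Gamma(az+1)$ has the form required of $\varphi$, so the last assertion follows from Lemma~\ref{rigid}.

Let $L$ be the inverse of $T:x^k\mapsto\gamma_kx^k$, and put $\delta=1/\gamma_0-1$, so that $|\delta|\le\frac12$. For $x>0$ and $s=x^{-1/a}$,
\begin{equation}\label{laplace}
Lg(x)=s\int_0^\infty\big(g(y^a)+\delta g(0)\big)e^{-sy}\,dy .
\end{equation}
We claim that if $g\neq0$ and $Z_+(g)\le r$, then $Lg$ has no positive zero of multiplicity at least $r+1$.

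Suppose it has one. Since $L$ commutes with dilations, we may assume that the zero is $x=1$. Let $y_1^a,\dots,y_m^a$, with $m\le r$ and $y_i>0$, be the positive zeros of $g$ listed with multiplicity. Set
$$
G(y)=g(y^a),\qquad u(y)=e^{-y}\prod_{i=1}^m(1-y/y_i).
$$
Differentiating the integral in \eqref{laplace} up to $m$ times at $s=1$ shows that $\int_0^\infty(G+\delta g(0))\,u\,dy=0$. The product $uG$ has constant sign on $(0,\infty)$, so
\begin{equation}\label{small}
0<\int_0^\infty|uG|\,dy\le\tfrac12\,|g(0)|\int_0^\infty|u|\,dy .
\end{equation}
Thus $g(0)\ne0$, and we may take $g(0)=1$. Factor $g$ into linear factors over $\CC$ and use \eqref{poisson} for each of them. For $y>0$ this gives
$$
\EE\log|G(yW)|\ge\sum_{i=1}^m\EE\log\big(1+(y\sigma/y_i)^a\big).
$$
Now apply Lemma~\ref{jensen} with $x=y/y_i$, the bound $\EE W<1$, and Jensen's inequality:
$$
\log|u(y)|\le\EE\log|u(yW)G(yW)|\le\log\EE|u(yW)G(yW)| .
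$$
Exponentiating, integrating over $y$ and using \eqref{moments}, we obtain
$$
\int_0^\infty|u|\,dy\le\EE W^{-1}\int_0^\infty|uG|\,dy<2\int_0^\infty|uG|\,dy .
$$
This contradicts \eqref{small}, and the claim follows.

Let $g\neq0$ and write $g=hp$, where $\deg h=Z_+(g)=r$ and $p$ has no positive zeros. By the claim, the spaces $U_j=L(p\,\RR_{j-1}[x])$, $1\le j\le r+1$, satisfy the hypothesis of Lemma~\ref{polya} on $(0,\infty)$. Hence $Z_+(Lg)\le Z_+(g)$. In other words, $Z_+(f)\le Z_+(Tf)$ for every nonzero $f$. Replacing $f(x)$ by $f(-x)$ gives the same for negative zeros. Since $T$ preserves the degree and the multiplicity of the zero at the origin, it is complex zero decreasing.
\end{proof}

\section{Rapidly decreasing sequences}

Let $f=\sum_ka_kx^k$ be a nonzero real polynomial. Consider the least concave majorant of the points
$$
\big(k,\ \log|a_k|-k^2\big),\qquad a_k\ne0,
$$
and let $k_0<\dots<k_m$ be the abscissae of its vertices, endpoints included. Let $s(f)$ be the number of sign changes in $a_{k_0},\dots,a_{k_m}$.

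Forsg{\aa}rd, Novikov and Shapiro \cite{FNS} bounded the number of real zeros by sign changes of this kind, with weights depending on the degree in place of $e^{-k^2}$. They conjectured that the weights $e^{-k^2}$ suffice in every degree, verified this up to degree four, and pointed out the connection with complex zero decreasing sequences. Their conjecture follows by applying the next theorem to $f(x)$ and $f(-x)$. The operators $x\,d/dx-\kappa$ in the proof come from Laguerre's proof of Descartes' rule. The point here is an estimate that does not depend on how many of them are applied.

\begin{theorem}\label{trop}
For every nonzero real polynomial $f$ we have $Z_+(f)\le s(f)$.
\end{theorem}

\begin{corollary}\label{hutch}
Every positive sequence with $\gamma_k^2\ge36\,\gamma_{k-1}\gamma_{k+1}$ for all $k\ge1$ is complex zero decreasing.
\end{corollary}

This is an analogue of Hutchinson's criterion \cite{Hu} for real-rootedness.

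\begin{example}
For $\alpha\ge5/2$ the second differences of $k^\alpha$ are at least $2^\alpha-2>\log36$. So $(e^{-k^\alpha})$ is complex zero decreasing. Whether such sequences have this property was asked by Craven and Csordas, see \cite{CC2,FNS}. By Lemma~\ref{rigid} they are not Laguerre sequences.
\end{example}

\begin{proof}[Proof of Theorem \ref{trop}]
Call the intervals $[k_i,k_{i+1}]$ \emph{gaps}. Let $\phi(t)=\prod_\kappa(t-\kappa)$, where $\kappa$ runs over the midpoints of the $s(f)$ gaps with $a_{k_i}a_{k_{i+1}}<0$. By Rolle's theorem applied to $x^{-\kappa}f$, the operator $x\,d/dx-\kappa$ lowers the number of positive zeros by at most one. It therefore suffices to show that
$$
F(x)=\sum_k\phi(k)a_kx^k
$$
has no positive zeros. The terms with indices $k_0,\dots,k_m$ are nonzero and have the same sign. Fix $x>0$ and put $b_k=|\phi(k)a_k|x^k$. We show that $\sum_ib_{k_i}$ exceeds the sum of all the other $b_k$.

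Consider a gap $[k_i,k_{i+1}]$ of length $n\ge2$. For $0<j<n$ put $t=j/n$ and
$$
R_j=\frac{|\phi(k_i+j)|}{|\phi(k_i)|^{1-t}\,|\phi(k_{i+1})|^t}.
$$
The definition of the vertices and the inequality of arithmetic and geometric means give
\begin{equation}\label{amgm}
b_{k_i+j}\le R_je^{-j(n-j)}\,b_{k_i}^{1-t}b_{k_{i+1}}^t\le R_je^{-j(n-j)}\big((1-t)b_{k_i}+t\,b_{k_{i+1}}\big).
\end{equation}
Sum \eqref{amgm} over $j$, and call the resulting coefficient of $b_{k_i}$ or $b_{k_{i+1}}$ the \emph{charge} of the gap on that vertex. A gap of length one has no charge. We must show that the total charge on each vertex is less than one.

A zero of $\phi$ at the midpoint of the gap itself contributes a factor less than one to $R_j$. A zero at distance $d$ to the left of $k_i$ contributes
$$
\rho_j(d)=\frac{d+j}{d^{1-t}(d+n)^t},
$$
and a zero at distance $d$ to the right of $k_{i+1}$ contributes $\rho_{n-j}(d)$. These factors are at least one, and they decrease with $d$ by the convexity of $1/d$. On either side, the midpoint of the $l$th gap is at distance at least $l-\frac12$. Hence
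$$
R_j\le\prod_{l=1}^\infty\rho_j(l-\tfrac12)\,\rho_{n-j}(l-\tfrac12)
=\frac{\Gamma(\frac12)\,\Gamma(n+\frac12)}{\Gamma(j+\frac12)\,\Gamma(n-j+\frac12)}
=\prod_{l=1}^j\frac{2n-2l+1}{2l-1}=:B_{n,j}.
$$
Since $B_{n,j}=B_{n,n-j}$, the charge on either endpoint is at most
$$
S_n=\frac12\sum_{j=1}^{n-1}B_{n,j}\,e^{-j(n-j)} .
$$
We have
$$
S_2=\tfrac32e^{-1}<0.56,\qquad S_3=5e^{-2}<0.68,\qquad S_4=7e^{-3}+\tfrac{35}6e^{-4}<0.46 .
$$
Let $n\ge5$. Then $B_{n,1}e^{-(n-1)}\le9e^{-4}<0.17$. For $2\le j\le n/2$ we have $B_{n,j}\le(2n-1)^j/3$ and $(2n-1)e^{-(n-j)}\le11e^{-3}<0.55$. Thus
$$
S_n<0.17+\tfrac13\sum_{j\ge2}0.55^j<0.4 .
$$
So every charge is less than one, and a gap of length at least four has charge less than $\frac12$.

It remains to consider a vertex $k_i$ at which both adjacent gaps have length at least two. By symmetry it is enough to show that the gap on its right has charge less than $\frac12$ on $k_i$ when $n=2$ or $n=3$. The midpoints to the left of $k_i$ are now at distances at least $1,\frac52,\frac72,\dots$. Therefore $R_j\le\eta_{n,j}B_{n,j}$, where $\eta_{n,j}=\rho_j(1)/\big(\rho_j(\frac12)\rho_j(\frac32)\big)$. Explicitly,
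\begin{gather*}
\eta_{2,1}=\tfrac8{15}\big(\tfrac{35}{16}\big)^{1/2}<0.79,\qquad
\eta_{3,1}=\tfrac8{15}\big(\tfrac{567}{256}\big)^{1/3}<0.70,\\
\eta_{3,2}=\tfrac{12}{35}\big(\tfrac{11907}{1024}\big)^{1/3}<0.78 .
\end{gather*}
For $n=2$ the charge is at most $\frac32e^{-1}\cdot0.79<0.44$. For $n=3$ it is at most $5e^{-2}\big(\frac23\cdot0.70+\frac13\cdot0.78\big)<0.493$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hutch}]
Let $T$ be the diagonal operator, let $f=\sum a_kx^k$ be nonzero, and fix a vertex $k_i$. A supporting line at this vertex gives $x_i>0$ such that
$$
|a_k|e^{-k^2}x_i^k\le|a_{k_i}|e^{-k_i^2}x_i^{k_i}\qquad\text{for all } k.
$$
Put $\mu_k=\gamma_ke^{k^2}$ and $\theta=e/6$. The hypothesis says that $\log\mu_k-k^2\log\theta$ is concave in $k$. So there is $\xi_i>0$ with
$$
\mu_k\xi_i^k\le\mu_{k_i}\xi_i^{k_i}\,\theta^{(k-k_i)^2}\qquad\text{for all } k.
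$$
Multiply the two inequalities and put $y_i=x_i\xi_i$. Since $2\sum_{j\ge1}\theta^{j^2}<0.993$, the term of index $k_i$ in $Tf(y_i)$ exceeds the sum of the absolute values of all other terms. Hence $Tf(y_i)$ has the sign of $a_{k_i}$. Moreover $y_0<\dots<y_m$, because the index of the dominant term cannot decrease as the argument grows. By Theorem~\ref{trop},
$$
Z_+(Tf)\ge s(f)\ge Z_+(f).
$$
The same holds for negative zeros, and $T$ preserves the degree and the multiplicity of the zero at the origin.
\end{proof}

\section{An open problem}

Lemma~\ref{kernel} is the only place in the proof of Theorem~\ref{main} where the rank is used. An operator of finite rank may annihilate polynomials with a real zero of arbitrarily high multiplicity. Lemma~\ref{polya} then no longer applies directly.

\begin{problem}
Let $T:\RR[x]\to\RR[x]$ have finite rank, and suppose that $Z_c\big(T((x-y)^nq)\big)\le\deg q$ for all $y\in\RR$, $n\ge0$ and nonzero $q\in\RR[x]$. Must $T$ be complex zero decreasing?
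\end{problem}

We have not determined the least admissible $a$ in Theorem~\ref{factorial} or the best constant in Corollary~\ref{hutch}. Our methods are one-dimensional, and they do not address the problem on convex cones posed in \cite[Problem 5.1]{Br}.

\end{document}
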